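\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,9in}]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}

\title[Fixed angle scattering with caustics]{Fixed angle inverse scattering for time-dependent media with caustics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth medium in $\R^{1+n}$, $n\geq2$, which may depend on time and is known at late times, is probed by plane waves with all time delays. We prove that $n+2$ incident directions determine the sound speed, or the potential, in the presence of an arbitrary Riemannian metric. Almost every choice of directions works, and no smallness, symmetry, convexity or absence of caustics is assumed. One direction is enough if one of the two media has no caustics. We also prove that $(n^2+5n+2)/2$ directions determine any globally hyperbolic, compactly supported perturbation of the Minkowski metric up to diffeomorphism.
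\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In fixed angle inverse scattering one sends plane waves from one direction, or from a few, and tries to identify the medium from the response. Ma and Salo \cite{MS} considered the operator $\p_t^2-\Delta_h+q(y)$, where $h$ is a known Riemannian metric. They determined $q$ from two opposite plane waves under three assumptions on $h$: there are no caustics, the two families of wave fronts coincide, and there is a strictly convex function. Their work raises two questions. Can the geometric assumptions be dropped, and can the metric itself be found? We answer both for media that may depend on time and are known at late times. The number of directions that we use depends only on the dimension.

Let $n\geq2$, write $x=(t,y)\in\R^{1+n}$, and let $B$ be the open unit ball of $\R^n$. All coefficients are smooth and real. We first consider
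\begin{equation}\label{eq:P}
P=\p_t^2-c(t,y)^2\Delta_h+q(t,y),
\end{equation}
where $h$ is a Riemannian metric on $\R^n$, $c>0$, and
\begin{equation}\label{eq:asm}
\left\{\begin{aligned}
&\text{$h$ is Euclidean, $c=1$ and $q=0$ for $|y|\geq1$,}\\
&\text{$c$ and $1/c$ are bounded,}\\
&\text{$c$ and $q$ are independent of $t$ for large positive $t$.}
\end{aligned}\right.
\end{equation}
For a direction $\omega\in S^{n-1}$ and a pulse $\rho\in C_c^\infty(\R)$, let $u_{\omega,\rho}$ solve
\begin{equation}\label{eq:wave}
Pu_{\omega,\rho}=0\ \text{ in }\R^{1+n},\qquad u_{\omega,\rho}=\rho(t-\omega\cdot y)\ \text{ for }t\ll0 .
\end{equation}
The data for the direction $\omega$ is the map
\[
\cF_\omega(P)\colon\ \rho\mapsto u_{\omega,\rho}|_{\R\times\p B}.
\]
Equivalently, one records the response to $\delta(t-\omega\cdot y-\tau)$ for every delay $\tau$. This response depends on $n+1$ variables, as do the coefficients. The problem with finitely many directions is therefore formally determined.

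\begin{thm}\label{thm:main}
Let $P_1$ satisfy \eqref{eq:P}--\eqref{eq:asm}. The following holds for almost every $(\omega_1,\dots,\omega_{n+2})\in(S^{n-1})^{n+2}$. Let $P_2$ be any operator satisfying \eqref{eq:P}--\eqref{eq:asm} with the same $h$, such that $P_1=P_2$ for large positive $t$, and such that either $q_1=q_2$ or $c_1=c_2$. If
\[
\cF_{\omega_i}(P_1)=\cF_{\omega_i}(P_2),\qquad i=1,\dots,n+2,
\]
then $P_1=P_2$.
\end{thm}

The exceptional null set depends only on $h$ and $c_1$, so the directions are chosen before the competitor $P_2$. They may all lie in an arbitrarily small cap. Caustics and trapped rays are allowed in both media.

Consider the null geodesics of $-dt^2+c^{-2}h$ which, in the remote past, are straight lines with velocity $(1,\omega)$. We say that $P$ has \emph{no caustics in the direction $\omega$} if each point of $\R\times\overline B$ lies on exactly one of them, and the parametrization of this family is a local diffeomorphism there. This is the analogue of the first assumption of \cite{MS}, and it is not a smallness condition.

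\begin{thm}\label{thm:one}
Let $P_1$ and $P_2$ be as in Theorem \ref{thm:main}, and assume that $P_1$ has no caustics in the direction $\omega$. If $\cF_\omega(P_1)=\cF_\omega(P_2)$, then $P_1=P_2$.
\end{thm}

The last theorem concerns the whole metric. For a Lorentzian metric $g$ of signature $(-,+,\dots,+)$, let $\Box_gu=-|g|^{-1/2}\p_a(|g|^{1/2}g^{ab}\p_bu)$, and define $\cF_\omega(\Box_g)$ through \eqref{eq:wave}.

\begin{thm}\label{thm:metric}
Let $g_1$ be a globally hyperbolic metric on $\R^{1+n}$ that is Minkowski outside $Q=[-T_0,T_0]\times\overline B$, and let $N=(n^2+5n+2)/2$. The following holds for almost every $(\omega_1,\dots,\omega_N)\in(S^{n-1})^N$. If $g_2$ is any other such metric and
\[
\cF_{\omega_i}(\Box_{g_1})=\cF_{\omega_i}(\Box_{g_2}),\qquad i=1,\dots,N,
\]
then $g_1=\Phi^*g_2$ for a diffeomorphism $\Phi$ of $\R^{1+n}$ that is the identity outside $Q$.
\end{thm}

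In three space dimensions, five directions determine a sound speed and thirteen determine a metric.

We do not solve the classical problem of determining a general \emph{time-independent} potential from one plane wave. Our proof needs the two media to agree at late times, so it covers a static medium only if that medium is eventually replaced by a known one. We also do not claim that the numbers $n+2$ and $N$ are optimal.

\subsection{Discussion and connection to the existing results}

For time-independent potentials and the Euclidean metric, Rakesh and Salo \cite{RS1,RS2} showed that two opposite directions suffice. Their proof and its extension in \cite{MS} adapt the Bukhgeim--Klibanov method \cite{BK}. Sound speeds close to a constant are studied in \cite{MPS}, and the Euclidean metric is distinguished from all others in \cite{ORS2}. In \cite{ORS3}, time-independent principal coefficients are recovered using additional experiments, under convexity and no caustics assumptions.

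For time-dependent potentials in Minkowski space, Stefanov \cite{St} proved uniqueness using all directions. Krishnan, Rakesh and Senapati \cite{KRS} obtained Lipschitz stability with formally determined data. The works closest to Theorem \ref{thm:metric} are by Oksanen, Rakesh and Salo. In \cite{ORS1} they use the same kind of data, with an explicit finite set of directions, and treat the case where $g_1$ is the Minkowski metric. In \cite{ORS4} they prove uniqueness in the Lorentzian Calder\'on problem when one of the metrics is close to Minkowski. See \cite{FO} for stability in a formally determined Lorentzian problem, \cite{AFO,CJLT} for results that use the full Dirichlet-to-Neumann map, and \cite{OS} for counterexamples on infinite cylinders. The new feature of Theorems \ref{thm:main} and \ref{thm:metric} is that a number of directions depending only on $n$ determines \emph{every} medium, with no condition on its rays.

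The proof examines a latest point $p$ at which the two media differ. It has three ingredients.
\begin{itemize}
\item Suppose that the earliest wave front is smooth near $p$ in both media. A backward energy estimate behind the front, averaged over the delay, then shows that the media agree near $p$. The idea of using a weight that grows in time and averaging over the delay comes from \cite{KRS}. Comparing two fronts through their eikonal and transport equations is in the spirit of \cite{ORS3,ORS4}.
\item Only the earliest front matters, whatever caustics follow it. Moreover, if this front is smooth at $p$ in the first medium, the data force it to be smooth in the second. Earliest light signals are used for nonlinear equations in \cite{KLU}.
\item For almost every choice of $n+2$ directions, the earliest fronts are never all singular at the same point. This follows from Sard's theorem on a fibre product.
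\end{itemize}
For Theorem \ref{thm:metric} we also use measured waves as coordinates. Identifying points through solutions is a familiar device; see \cite{LTU} and \cite{ORS1}.

Section \ref{sec:forward} describes the earliest front, and Section \ref{sec:energy} contains the energy estimates. The directions are chosen in Section \ref{sec:directions}. Theorems \ref{thm:main} and \ref{thm:one} are proved in Section \ref{sec:scalar}, and Theorem \ref{thm:metric} in Section \ref{sec:metric}.

\section{The analysis of the forward problem}\label{sec:forward}

\subsection{Notation and preliminaries}

Write $\Box=\p_t^2-\Delta$. We call
\[
P=-g^{ab}\p_a\p_b+b^a\p_a+q
\]
\emph{admissible} if $g$ is globally hyperbolic and $P=\Box$ outside a compact set. We put $P^0=P-q$. Time is oriented so that $\p_t$ points to the future near infinity. Fix $T$ such that $P=\Box$ for $|t|\geq T-1$, and let $\Sigma=\{t=-T\}$.

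The causal and chronological futures and pasts are denoted by $J^\pm$ and $I^\pm$. We use the following standard consequences of global hyperbolicity \cite{ON,BGP}.
\begin{itemize}
\item The causal relation is closed, and an inextendible causal curve eventually stays outside any given compact set, in both directions. In particular, $\Sigma$ is a Cauchy surface.
\item If $K$ is compact and $S$ is a spacelike Cauchy surface, then $J^\pm(K)\cap J^\mp(S)$ is compact.
\item $P$ has a unique retarded Green operator. It acts on compactly supported distributions, is continuous from $C_c^\infty$ to $C^\infty$, and propagates supports into the causal future.
\end{itemize}
We also use the following result \cite[Theorem 10.51]{ON}.

\smallskip
\noindent(F) \emph{Let $\beta$ be a causal curve from a spacelike submanifold $S$ to a point $x$, and suppose that no timelike curve joins $S$ to $x$. Then, up to parametrization, $\beta$ is a null geodesic normal to $S$ with no focal point of $S$ before $x$.}

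\subsection{Rays and first arrivals}

For $\omega\in S^{n-1}$ and $z\in\R^n$, let $\gamma_{\omega,z}$ be the maximal geodesic with $\gamma_{\omega,z}(0)=(-T,z)$ and $\dot\gamma_{\omega,z}(0)=(1,\omega)$. We call it a \emph{ray} with direction $\omega$ and \emph{delay} $\tau=-T-\omega\cdot z$. Let $\cN$ be the set of triples $(\omega,z,r)$ for which $\gamma_{\omega,z}(r)$ is defined, and put $\pi(\omega,z,r)=\gamma_{\omega,z}(r)$.

Every null geodesic crosses $\Sigma$ once, transversally. Hence $\cN$ is diffeomorphic to the sphere bundle of future null directions over $\R^{1+n}$, and $\pi$ is a proper submersion. A point of $\cN$ is \emph{nondegenerate} if $(\pi,\omega)\colon\cN\to\R^{1+n}\times S^{n-1}$ is a local diffeomorphism there. Each of the following conditions is equivalent to this:
\begin{itemize}
\item $(z,r)\mapsto\gamma_{\omega,z}(r)$ is a local diffeomorphism at the point;
\item $d\omega$ maps $\ker d\pi$ onto $T_\omega S^{n-1}$.
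\end{itemize}
If $J$ is the variation field of a family of null geodesics, then $g(\dot\gamma,J)$ is constant along $\gamma$. Evaluating at $r=0$ gives $g(\dot\gamma,d\pi)=\omega\cdot dz$ on $\cN$, that is,
\begin{equation}\label{eq:gauss}
d\tau=-g(\dot\gamma,d\pi)-z\cdot d\omega .
\end{equation}

Define the \emph{first arrival function}
\[
\phi(x)=\phi_\omega(x)=\sup\{t-\omega\cdot y:\ (t,y)\in J^-(x),\ t\leq-T\}.
\]
A ray through $x$ with direction $\omega$ has delay at most $\phi(x)$. If equality holds, we call it a \emph{first ray} at $x$. The point $x$ is \emph{regular} for $\omega$ if there is exactly one first ray at $x$, and it is nondegenerate at $x$. Let $\cR$ be the set of regular points. It contains $\{t\leq-T+1\}$, where $\phi=t-\omega\cdot y$.

\begin{lem}\label{lem:geom}
Fix $\omega$.
\begin{enumerate}
\item[(a)] The function $\phi$ is finite, continuous, and nondecreasing along future causal curves. There is a first ray at every point.
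\item[(b)] Let $\alpha$ be a nonconstant future causal curve from $x'\in\{t\geq-T\}$ to $x$, with $\phi(x')=\phi(x)$. Then $x'$ is regular, and $\alpha$ continues the first ray at $x'$.
\item[(c)] The set $\cR$ is open and dense. On it $\phi$ is smooth, and $L=-\nabla^g\phi$ is the velocity of the first ray. In particular $g(d\phi,d\phi)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Monotonicity is clear from the definition. If $x$ lies after $\Sigma$, the supremum is attained on the compact set $J^-(x)\cap\Sigma$. Let $S=\Sigma\cap\{\phi=\phi(x)\}$, a spacelike plane of codimension two, and let $\beta$ be any causal curve from $S$ to $x$. No timelike curve joins $S$ to $x$, since its initial point could be moved so as to increase $t-\omega\cdot y$. By (F), $\beta$ is a null geodesic with initial direction $(1,\pm\omega)$ and with no focal point before $x$. The minus sign is excluded because $\phi$ is constant along $\beta$. Thus $\beta$ is a first ray at $x$.

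If $x_k\to x$, then by properness of $\pi$ the first rays at $x_k$ subconverge to a ray through $x$. This shows that $\phi$ is upper semicontinuous. It is lower semicontinuous because $J^-(x)$ may be replaced by $I^-(x)$ in its definition. This proves (a).

In (b), any first ray at $x'$ followed by $\alpha$ is a curve $\beta$ as above. It is therefore an unbroken geodesic, which proves that the first ray at $x'$ is unique. Suppose that it is degenerate at $x'=\gamma(r)$. Then $r>0$, and the differential of $(z,r)\mapsto\gamma_{\omega,z}(r)$ annihilates a vector $(v,\lambda)$ with $v\neq0$. By \eqref{eq:gauss} we have $\omega\cdot v=0$. Hence $J=\p_z\gamma_{\omega,z}\,v$ is the variation field of geodesics normal to $S$. So is $J(r')+\lambda(r'/r)\dot\gamma(r')$, which is nonzero at $r'=0$ and vanishes at $r'=r$. Thus $x'$ is a focal point before $x$, a contradiction.

Density in (c) follows from (b), applied to the earlier points of a first ray. If $x_k\to x\in\cR$, any first rays at $x_k$ converge in $\cN$ to the first ray at $x$. By nondegeneracy they are unique and nondegenerate for large $k$. Hence $\cR$ is open, and near $x$ the function $\phi$ is the delay composed with a local inverse of $(z,r)\mapsto\gamma_{\omega,z}(r)$. The formula for $L$ is \eqref{eq:gauss}.
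\end{proof}

\subsection{Representation of the solution}

Let $H$ be the Heaviside function. Let $U(x,\tau)$ solve $PU=0$ with $U=H(t-\omega\cdot y-\tau)$ for $t\leq-T$. Then
\begin{equation}\label{eq:uU}
u_{\omega,\rho}(x)=\int\rho'(\tau)U(x,\tau)\,d\tau .
\end{equation}
By finite speed of propagation, $U=0$ where $\tau>\phi(x)$. Hence, over any open set, $U$ is determined for $\tau>\tau_0$ by the waves $u_{\omega,\rho}$ with $\supp\rho\subset(\tau_0,\infty)$.

For a function $V(x,s)$ with $x\in\cR$, put
\[
\cP V=PV+(2L+P^0\phi)\p_sV .
\]
The eikonal equation gives $P[V(x,\phi-\tau)]=(\cP V)(x,\phi-\tau)$ and
\begin{equation}\label{eq:jump}
P\big[V(x,\phi-\tau)H(\phi-\tau)\big]=(\cP V)(x,\phi-\tau)H(\phi-\tau)+(2L+P^0\phi)V(x,0)\,\delta(\phi-\tau).
\end{equation}

\begin{lem}\label{lem:front}
Let $x_0\in\cR$. There are a neighbourhood $\cO$ of $x_0$, a number $\varepsilon>0$ and $V\in C^\infty(\cO\times[0,\varepsilon])$ such that
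\[
U(x,\tau)=V(x,\phi(x)-\tau)H(\phi(x)-\tau)\qquad\text{for }x\in\cO,\ \tau>\phi(x)-\varepsilon .
\]
The amplitude $a=V(\cdot,0)$ does not depend on $q$, and
\begin{equation}\label{eq:front}
\cP V=0,\qquad(2L+P^0\phi)a=0,\qquad a>0 .
\end{equation}
\end{lem}

\begin{proof}
We may assume that $x_0$ lies after $\Sigma$. By Lemma \ref{lem:geom}, $\cR$ contains, together with each point, the earlier part of its first ray. We can therefore solve on $\cR$ the transport equations
\[
(2L+P^0\phi)a_0=0,\qquad(2L+P^0\phi)a_{j+1}=-Pa_j ,
\]
with $a_0=1$ and $a_j=0$, $j\geq1$, near $\Sigma$. Note that $a_0>0$.

Let $\Gamma$ be the part of the first ray between $\Sigma$ and $x_0$. Lemma \ref{lem:geom}(b) gives
\[
\Gamma=J^-(x_0)\cap\{t\geq-T\}\cap\{\phi\geq\phi(x_0)\}.
\]
Choose $\kappa\in C_c^\infty(\cR)$ equal to $1$ on an open neighbourhood $\mathcal W$ of $\Gamma$. By compactness and closedness of the causal relation, there are $x_1\in I^+(x_0)$ and $\tau_1<\phi(x_0)$ with
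\begin{equation}\label{eq:tube}
J^-(x_1)\cap\{t\geq-T\}\cap\{\phi\geq\tau_1\}\subset\mathcal W .
\end{equation}
Borel's lemma provides a smooth $\tilde V(x,s)$, for $x$ near $\supp\kappa$, with $\p_s^j\tilde V(\cdot,0)=a_j$ for all $j$ and $\tilde V=1$ near $\Sigma$. Then $\cP\tilde V$ vanishes to infinite order at $s=0$.

Put $\tilde U=\kappa\tilde V(x,\phi-\tau)H(\phi-\tau)$ and $D=I^-(x_1)\cap\{t>-T\}$. By \eqref{eq:jump} and \eqref{eq:tube}, $P\tilde U$ is smooth on $D\times(\tau_1,\infty)$, and $U-\tilde U$ vanishes there for $t$ near $-T$. Since $D$ is causally convex, uniqueness and regularity for the retarded problem show that $U-\tilde U$ is smooth on $D\times(\tau_1,\infty)$. It vanishes for $\tau>\phi(x)$. This gives the representation with $a=a_0$, and \eqref{eq:front} follows from \eqref{eq:jump}.
\end{proof}

We call $(\phi,V)$ the \emph{front} at $x_0$. The lemma shows that the graph of $\phi$ over $\cR$ lies in $\supp U$. Since $\cR$ is dense and $\phi$ is continuous,
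\begin{equation}\label{eq:top}
\phi(x)=\max\{\tau:\ (x,\tau)\in\supp U\}\qquad\text{for every }x .
\end{equation}

The next lemma is the reason why no assumption on the second medium is needed.

\begin{lem}\label{lem:transfer}
Let $P_1,P_2$ be admissible, and let $p$ be regular for $g_1$ and $\omega$. Let $\Phi$ be a diffeomorphism from a neighbourhood $\cO$ of $p$ onto an open set. Let $\psi\in C^\infty(\cO)$ vanish at $p$, have $g_1$-timelike differential, and increase towards the future. Assume that on $\cO_+=\cO\cap\{\psi>0\}$ the map $\Phi$ is an isometry from $g_1$ to $g_2$ preserving the time orientation, and that
\[
U_2(\Phi(x),\tau)=U_1(x,\tau)\qquad\text{for }x\in\cO_+,\ \tau>\tau_0,
\]
where $\tau_0<\phi_1(p)$. Then $\Phi(p)$ is regular for $g_2$ and $\omega$. The pullback of the front $(\phi_2,V_2)$ agrees with $(\phi_1,V_1)$ for $x\in\cO_+$ near $p$ and small $s$.
\end{lem}

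\begin{proof}
By \eqref{eq:top}, $\phi_2\circ\Phi=\phi_1$ on $\cO_+$ near $p$. By continuity this also holds at $p$. The integral curve of $L_1$ starting at $p$ is null, enters $\cO_+$ immediately, and keeps $\phi_1$ constant. Its image under $\Phi$ is thus a future causal curve from $\Phi(p)$ along which $\phi_2$ is constant. Lemma \ref{lem:geom}(b) shows that $\Phi(p)$ is regular; if $\Phi(p)$ lies before $\Sigma$, this is automatic. The last claim follows from Lemma \ref{lem:front}.
\end{proof}

\section{Some energy estimates}\label{sec:energy}

This section is local. We work in arbitrary coordinates near a point $p$, with an operator
\[
P=-G^{ab}\p_a\p_b+b^a\p_a+q ,
\]
where $G$ is Lorentzian. The function $\psi$ satisfies $\psi(p)=0$ and $G(d\psi,d\psi)<0$. A \emph{front} for $P$ now means any smooth pair $(\phi,V)$ satisfying $G(d\phi,d\phi)=0$, $G(d\phi,d\psi)<0$ and \eqref{eq:front}, where $L=-G(d\phi,d\,\cdot\,)$. This notion is invariant under changes of coordinates and under multiplication of $P$ by a positive function.

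For $\delta>0$ put
\[
\theta=\psi-|x-p|^2+\delta,\qquad A=\{\theta>0\}\cap\{\psi<0\}.
\]
The lens $A$ lies in $\{|x-p|^2<\delta\}$, and $A\cup\{\psi\geq0\}$ is a neighbourhood of $p$. We take $\delta$ so small that, on $\overline A$, the covector $d\theta$ is timelike and in the same cone as $d\psi$, and the oscillation of $\phi$ is less than $\varepsilon$. Write
\[
\norm{v}^2=\int_Ae^{\sigma\theta}|v|^2\,dx .
\]
All constants, including those implicit in $\lesssim$, are independent of the large parameter $\sigma$.

\begin{lem}\label{lem:energy}
The following hold for large $\sigma$.
\begin{enumerate}
\item[(a)] If $v$ is smooth and vanishes for $\psi\geq0$, then $\norm{v}+\norm{dv}\lesssim\sigma^{-1}\norm{Pv}$.
\item[(b)] If $W(x,s)$ is smooth, vanishes for $\psi\geq0$, and satisfies $|\cP W(x,s)|\leq m(x)$ for $0\leq s\leq\varepsilon$, then
\[
\norm{W(\cdot,0)}+\norm{LW(\cdot,0)}\lesssim\sigma^{-1/2}\norm{m}.
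\]
\end{enumerate}
\end{lem}

\begin{proof}
Define a vector field $J$ by its action on covectors $\xi$:
\[
J\cdot\xi=G(\xi,dv)\,G(d\theta,dv)-\tfrac12G(\xi,d\theta)\big(G(dv,dv)+v^2\big).
\]
At a given point choose an orthonormal coframe $e^0,\dots,e^n$ in which $d\theta$ and $d\phi$ are positive multiples of $e^0$ and $e^0-e^n$. Then $J\cdot d\theta$ is a positive multiple of $v_0^2+\dots+v_n^2+v^2$, and $J\cdot d\phi$ is a positive multiple of $(v_0+v_n)^2+v_1^2+\dots+v_{n-1}^2+v^2$. Thus
\begin{equation}\label{eq:pos}
J\cdot d\theta\gtrsim|dv|^2+v^2,\qquad J\cdot d\phi\gtrsim(Lv)^2+v^2 .
\end{equation}
Differentiation gives $\p_aJ^a=-(Pv)\,G(d\theta,dv)+O(|dv|^2+v^2)$. For large $\sigma$ it follows that
\begin{equation}\label{eq:div}
\p_a(e^{\sigma\theta}J^a)\geq e^{\sigma\theta}\big(c_0\sigma(|dv|^2+v^2)-C\sigma^{-1}|Pv|^2\big),\qquad c_0>0 .
\end{equation}
Integrate this over $A$. There is no flux through $\{\psi=0\}$. On $\{\theta=0\}$ the outward conormal is $-d\theta/|d\theta|$, so the outward flux is nonpositive by \eqref{eq:pos}. This proves (a).

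For (b), take $\tau\in\phi(A)$ and $v=W(x,\phi(x)-\tau)$, and integrate \eqref{eq:div} over $A\cap\{\phi>\tau\}$. There $|Pv|\leq m$. The additional boundary part $\{\phi=\tau\}$ has outward conormal $-d\phi/|d\phi|$. On it $v=W(\cdot,0)$, and $Lv=LW(\cdot,0)$ because $L\phi=0$. Hence \eqref{eq:pos} gives
\[
\int_{A\cap\{\phi=\tau\}}e^{\sigma\theta}\big(|LW(\cdot,0)|^2+|W(\cdot,0)|^2\big)\frac{dS}{|d\phi|}\lesssim\sigma^{-1}\norm{m}^2 ,
\]
uniformly in $\tau$. Integrate over the bounded set $\phi(A)$ and use the coarea formula.
\end{proof}

\begin{prop}\label{prop:compare}
Let $(\phi_j,V_j)$ be fronts for $P_j$, $j=1,2$. Assume that the two operators and the two fronts agree where $\psi>0$. Put $E=|G_1-G_2|+|b_1-b_2|+|q_1-q_2|$.
\begin{enumerate}
\item[(a)] For small $\delta$ and large $\sigma$,
\[
\norm{(G_1-G_2)(d\phi_1,d\phi_1)}\lesssim\sigma^{-1}\norm{E}.
\]
\item[(b)] If $P_1^0=P_2^0$, $\phi_1=\phi_2$ and $V_1(\cdot,0)=V_2(\cdot,0)$, then $q_1=q_2$ near $p$.
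\end{enumerate}
\end{prop}

\begin{proof}
Put $\chi=\phi_1-\phi_2$, $W=V_1-V_2$ and $W_0=W(\cdot,0)$. Thus the two waves are compared at equal values of $s$, each measured from its own front. We have
\[
|L_1-L_2|\lesssim E+|d\chi|,\qquad P_1^0\phi_1-P_2^0\phi_2=P_1^0\chi+O(E).
\]
Since $\cP_1W=(\cP_2-\cP_1)V_2$, this gives $|\cP_1W|\lesssim E+|d\chi|+|P_1^0\chi|$. By Lemma \ref{lem:energy}(b),
\begin{equation}\label{eq:c1}
\norm{W_0}+\norm{L_1W_0}\lesssim\sigma^{-1/2}\big(\norm{E}+\norm{d\chi}+\norm{P_1^0\chi}\big).
\end{equation}
Subtracting the transport equations in \eqref{eq:front} gives, with $a_2=V_2(\cdot,0)>0$,
\[
(2L_1+P_1^0\phi_1)W_0+2(L_1-L_2)a_2+(P_1^0\phi_1-P_2^0\phi_2)a_2=0 .
\]
Therefore
\begin{equation}\label{eq:c2}
\norm{P_1^0\chi}\lesssim\norm{W_0}+\norm{L_1W_0}+\norm{E}+\norm{d\chi}.
\end{equation}
Lemma \ref{lem:energy}(a), applied to $P_1^0$, gives
\begin{equation}\label{eq:c3}
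\norm{d\chi}\lesssim\sigma^{-1}\norm{P_1^0\chi}.
\end{equation}
Insert \eqref{eq:c1} and \eqref{eq:c3} into \eqref{eq:c2} and absorb. We obtain $\norm{P_1^0\chi}\lesssim\norm{E}$, and then $\norm{d\chi}\lesssim\sigma^{-1}\norm{E}$. Finally, the two eikonal equations imply
\[
(G_1-G_2)(d\phi_1,d\phi_1)=-G_2(d\chi,d\phi_1+d\phi_2).
\]
This proves (a).

In case (b) put $f=q_1-q_2$ and $W'=\p_sW$. Then $\cP_1W=-fV_2$ and $W_0=0$. Setting $s=0$, and separately differentiating in $s$, we get
\[
(2L_1+P_1^0\phi_1)W'(\cdot,0)=-fa_2,\qquad|\cP_1W'|\lesssim|f| .
\]
Lemma \ref{lem:energy}(b) now gives $\norm{f}\lesssim\sigma^{-1/2}\norm{f}$. So $f=0$ in $A$.
\end{proof}

\section{The choice of the directions}\label{sec:directions}

Let $Y$ be a manifold. We call $Z\subset Y\times S^{n-1}$ \emph{thin} if there are countably many manifolds $\cZ$, each with a submersion $\pi\colon\cZ\to Y$ and a smooth map $\omega\colon\cZ\to S^{n-1}$, with the following property. Every point of $Z$ is the image under some $(\pi,\omega)$ of a point at which $d\omega|_{\ker d\pi}$ has rank at most $n-2$. The rank condition is automatic when the fibres of $\pi$ have dimension $n-2$.

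Countable unions of thin sets are thin. The preimage of a thin set under a map $Y'\times S^{n-1}\to Y\times S^{n-1}$ induced by a smooth map $Y'\to Y$ is thin as well, since submersions can be pulled back.

\begin{lem}\label{lem:sard}
Let $Z$ be thin and $M>\dim Y$. For almost every $(\omega_1,\dots,\omega_M)$, there is no $\eta\in Y$ such that $(\eta,\omega_i)\in Z$ for all $i$.
\end{lem}

\begin{proof}
Choose $\cZ_1,\dots,\cZ_M$ from the countable family. Their fibre product over $Y$ is a manifold, and it maps smoothly to $(S^{n-1})^M$. In each of its tangent spaces, the subspace $\bigoplus_i\ker d\pi_i$ has codimension $\dim Y$. At a point where all $M$ rank conditions hold, the map therefore has rank at most
\[
\dim Y+M(n-2)<M(n-1).
\]
Hence every exceptional tuple is a critical value of one of countably many smooth maps. Sard's theorem finishes the proof.
\end{proof}

\begin{prop}\label{prop:directions}
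Let $g$ be the metric of an admissible operator.
\begin{enumerate}
\item[(a)] For almost every $(\omega_1,\dots,\omega_{n+2})$, each point of $\R^{1+n}$ is regular for at least one $\omega_i$.
\item[(b)] For almost every $(\omega_1,\dots,\omega_N)$, where $N=(n^2+5n+2)/2$, the following holds at each point $x$. Suppose that a quadratic form on $T_x^*\R^{1+n}$ vanishes at $d\phi_{\omega_i}(x)$ for every $i$ such that $x$ is regular for $\omega_i$. Then it is a multiple of $g^{-1}(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
We claim that $Z_0=\{(x,\omega):x\text{ is not regular for }\omega\}$ is thin. Let $(x,\omega)\in Z_0$. If some ray through $x$ with direction $\omega$ is degenerate at $x$, we use $\cZ=\cN$. Otherwise there are two distinct nondegenerate first rays $\gamma_{\omega,z}$ and $\gamma_{\omega,z'}$ at $x$.

Cover the nondegenerate part of $\cN$ by countably many open sets on which $(\pi,\omega)$ is injective. On each of them the delay is a smooth function $\varphi(x,\omega)$, and $d_\omega\varphi=-z\cdot d\omega$ by \eqref{eq:gauss}. Let $\varphi,\varphi'$ be branches corresponding to our two rays. Their delays are equal, so $z-z'$ is a nonzero vector orthogonal to $\omega$. Thus $(x,\omega)$ belongs to
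\[
\{\varphi=\varphi',\ d_\omega(\varphi-\varphi')\neq0\}.
\]
This hypersurface projects submersively to $\R^{1+n}$, with fibres of dimension $n-2$. There are countably many pairs of branches, so the claim holds. Lemma \ref{lem:sard} with $Y=\R^{1+n}$ gives (a).

For (b), let $Y$ be the set of pairs $(x,[k])$, where $[k]$ is a line in the space of quadratic forms on $T_x^*\R^{1+n}$ modulo $g^{-1}(x)$. Then
\[
\dim Y=(n+1)+\tfrac12(n+1)(n+2)-2=N-1 .
\]
Let $Z$ consist of those $((x,[k]),\omega)$ for which either $(x,\omega)\in Z_0$, or $x$ is regular and $k$ vanishes at $d\phi_\omega(x)$. By Lemma \ref{lem:sard} it suffices to show that $Z$ is thin. The first part of $Z$ is the pullback of $Z_0$.

For the second part, pull $\cN$ back to $Y$. Locally on $Y$, choose a smooth representative $k$ and an orthonormal frame, so that null directions are written as $(1,\nu)$ with $\nu\in S^{n-1}$. Evaluating $k$ on the corresponding null covector gives a smooth function $K(x,[k],\nu)$ which is polynomial in $\nu$. It does not vanish identically on any fibre, since a quadratic form that vanishes on the null cone is a multiple of the metric. In analytic charts for $\nu$, each zero of $K$ therefore has finite order in $\nu$. It then lies in one of the countably many hypersurfaces
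\[
\{\p_\nu^\alpha K=0,\ d_\nu\p_\nu^\alpha K\neq0\}.
\]
These project submersively to $Y$, with fibres of dimension $n-2$. By Lemma \ref{lem:geom}(c), their images under $(\pi,\omega)$ cover the second part of $Z$.
\end{proof}

\section{Recovery of the sound speed and the potential}\label{sec:scalar}

We first pass from boundary data to the state at late times. Write $u_j$ for the wave \eqref{eq:wave} in the $j$th medium.

\begin{lem}\label{lem:late}
Let $P_1,P_2$ be as in Theorem \ref{thm:main}, with $P_1=P_2$ for $t\geq t_0$. Alternatively, let $P_j=\Box_{g_j}$ be as in Theorem \ref{thm:metric}, with $t_0=T_0$. If $\cF_\omega(P_1)=\cF_\omega(P_2)$, then $u_1=u_2$ on $\{|y|\geq1\}\cup\{t\geq t_0\}$ for every pulse $\rho$.
\end{lem}

\begin{proof}
For $|y|\geq1$, the function $w=u_1-u_2$ solves the free wave equation with zero Dirichlet data, and it vanishes for $t\ll0$. So it vanishes there, by the energy identity.

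For some $t_1\geq t_0$ we have $P_1w=0$ in $\{t>t_1\}$, where the coefficients are independent of time. Tataru's unique continuation theorem \cite{Ta}, in its global form \cite{KKL}, states that such a solution vanishes at $(t,y)$ whenever $t-t_1$ exceeds the travel time from $y$ to $\{|y|>1\}$. Thus $w=0$ for large $t$. Uniqueness for the backward Cauchy problem gives $w=0$ for $t\geq t_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:one}]
Fix $\zeta\in C_c^\infty(\R;[0,1])$ equal to $1$ on $[-1,1]$. For a positive integer $m$ let
\[
P_j^{(m)}=\zeta(t/m)P_j+(1-\zeta(t/m))\Box .
\]
These operators are admissible, since their metrics have the form $-dt^2+h_t$ with $h_t$ uniformly equivalent to the Euclidean metric. For Theorem \ref{thm:main}, choose the directions so that Proposition \ref{prop:directions}(a) holds for all the operators $P_1^{(m)}$. This excludes a null set that depends only on $h$ and $c_1$.

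Suppose that $P_1\neq P_2$. The support of $P_1-P_2$ lies in $\R\times\overline B$ and is bounded above in time. Choose a point $p$ of this support with maximal time coordinate $t_0$. We will show that $P_1=P_2$ near $p$, which is a contradiction.

From now on $\phi_j$ and $U_j$ refer to $P_j^{(m)}$. The wave speeds have a positive lower bound that is independent of $m$. Follow the straight ray with direction $\omega$ up to the point $-\omega\in\p B$, and then travel to $p$ at this minimal speed. This shows that $\phi_1(p)\geq t_0-R$, with $R$ independent of $m$ and $\omega$. Fix $m>|t_0|+1$ so large that $\phi_1(p)>1-m$ for all $\omega$.

A plane wave with delay $\tau>1-m$ reaches $\R\times\overline B$ only after the time $-m$. Up to the time $m$ it is therefore unaffected by the cutoff. By Lemma \ref{lem:late}, for each measured direction,
\begin{equation}\label{eq:Ueq}
U_1(x,\tau)=U_2(x,\tau)\qquad\text{for }t_0<t<m,\ \tau>1-m .
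\end{equation}

The point $p$ is regular for $P_1^{(m)}$ and one of the measured directions. In Theorem \ref{thm:main} this holds by our choice of the directions. In Theorem \ref{thm:one}, a first ray at $p$ has delay greater than $1-m$. Up to $p$, it and its neighbours are then rays of $P_1$, so it is unique and nondegenerate. Fix such a direction.

Apply Lemma \ref{lem:transfer} with $\Phi=\mathrm{id}$, $\psi=t-t_0$ and $\tau_0=1-m$, using \eqref{eq:Ueq}. It gives fronts for $P_1$ and $P_2$ near $p$ which agree for $t>t_0$.

If $c_1=c_2$, then $\phi_1=\phi_2$, and the two amplitudes agree by Lemma \ref{lem:front}. Proposition \ref{prop:compare}(b) gives $q_1=q_2$ near $p$.

If $q_1=q_2$, put $f=c_1^2-c_2^2$. Then $E\lesssim|f|$, and
\[
(G_1-G_2)(d\phi_1,d\phi_1)=f\,|d_y\phi_1|_h^2 .
\]
Here $d_y\phi_1\neq0$, because $d\phi_1$ is a nonzero null covector. Proposition \ref{prop:compare}(a) gives $\norm{f}\lesssim\sigma^{-1}\norm{f}$, so $c_1=c_2$ near $p$.
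\end{proof}

\section{Recovery of the metric}\label{sec:metric}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
Choose the directions so that Proposition \ref{prop:directions}(b) holds for $g_1$. By a \emph{measured wave} we mean a pair $(u_1,u_2)$ of solutions of \eqref{eq:wave} in the two media, with the same pulse and the same direction $\omega_i$. Write $\phi_{j,i}$ for the first arrival function of $g_j$ and $\omega_i$.

For a point $p$, let $\mathcal I(p)$ be the set of those $i$ for which $p$ is regular for $g_1$ and $\omega_i$. The covectors $d\phi_{1,i}(p)$, $i\in\mathcal I(p)$, span $T_p^*\R^{1+n}$. Indeed, if they all annihilated a vector $v\neq0$, then $v\otimes v$ would contradict Proposition \ref{prop:directions}(b). In particular the directions are not all equal, and we may assume that $\omega_1\neq\omega_2$.

\smallskip
\emph{Step 1: the largest known region.} By a \emph{future set} we mean a nonempty open set $\cU$ with $I^+(\cU)\subset\cU$ for the metric $g_1$. Any two points have a common point in their chronological futures. Hence future sets are connected, and the intersection of two of them is again a future set.

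Call $(\cU,\Phi)$ a \emph{match} if $\cU$ is a future set, $\Phi\colon(\cU,g_1)\to(\R^{1+n},g_2)$ is a local isometry that equals the identity on some future set, and $u_2\circ\Phi=u_1$ on $\cU$ for all measured waves. Such a map $\Phi$ preserves the time orientation. Two local isometries of a connected open set that agree on a nonempty open subset coincide. So any two matches agree on their common domain.

Let $C=\{t\leq T_0,\ |y|\leq1+T_0-t\}$. By Lemma \ref{lem:late}, the identity on the complement of $C$ is a match. Hence there is a largest match $(\cU,\Phi)$, and the complement of $\cU$ lies in $C\subset J^-(Q)$. By \eqref{eq:uU} and \eqref{eq:top},
\begin{equation}\label{eq:phieq}
\phi_{2,i}\circ\Phi=\phi_{1,i}\quad\text{on }\cU .
\end{equation}

Suppose that $\cU\neq\R^{1+n}$. By \cite{BS}, $g_1$ has a smooth time function $\psi$ with timelike differential whose level sets are Cauchy surfaces. The sets $J^-(Q)\cap\{\psi\geq r\}$ are compact, so $\psi$ attains its maximum on the complement of $\cU$ at some point $p$. Normalize $\psi(p)=0$. Then $\{\psi>0\}\subset\cU$.

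\smallskip
\emph{Step 2: coordinates made of waves.} Let $i\in\mathcal I(p)$, and let $(\phi,V)$ be the corresponding front at $p$. Take the pulse $\rho(\tau)=\epsilon\rho_0((\tau-\phi(p))/\epsilon)$, where $\rho_0\in C_c^\infty(\R)$ and $\rho_0'(0)=1$. For small $\epsilon$, formula \eqref{eq:uU} and an integration by parts give, near $p$,
\[
u_1=a\,\rho(\phi)+\int_0^\infty\rho(\phi-s)\,\p_sV(x,s)\,ds .
\]
Thus $du_1(p)=a(p)\,d\phi(p)+O(\epsilon)$. By the spanning property, there are $n+1$ measured waves whose first members form a coordinate system $X_1$ near $p$. Let $X_2$ be the map formed by their second members. Then $X_2\circ\Phi=X_1$ on $\cU$.

Take $x_k\to p$ with $\psi(x_k)>0$. We claim that the sequence $\Phi(x_k)$ is bounded. Fix $p_+\in I^+(p)$. For large $k$ there is a timelike curve in $\cU$ from $x_k$ to $p_+$. Together with \eqref{eq:phieq}, this shows that $\Phi(x_k)$ lies in
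\[
J^-_{g_2}(\Phi(p_+))\cap\{\phi_{2,1}\geq-R\}\cap\{\phi_{2,2}\geq-R\}
\]
for some $R$. The part of this set in $\{t\geq-T\}$ is compact. On the remaining part we have $|y|\leq|t|+R'$ for some $R'$, and $t-\omega_i\cdot y\geq-R$ for $i=1,2$. Adding the last two inequalities gives
\[
2|t|-2R\leq|\omega_1+\omega_2|\,(|t|+R').
\]
Since $|\omega_1+\omega_2|<2$, the claim follows.

Pass to a subsequence with $\Phi(x_k)\to p_2$. The matrix $g_2(dX_2^a,dX_2^b)$ at $p_2$ equals the matrix $g_1(dX_1^a,dX_1^b)$ at $p$, which is invertible. So $X_2$ is a coordinate system near $p_2$, and $X_2(p_2)=X_1(p)$. Define $\tilde\Phi=X_2^{-1}\circ X_1$ on a small neighbourhood $\cO$ of $p$, chosen so that $\cO_+=\cO\cap\{\psi>0\}$ is connected. The subset of $\cO_+$ where $\Phi=\tilde\Phi$ is closed. It is open because $X_2$ is injective near $p_2$, and it contains $x_k$ for large $k$. Hence $\tilde\Phi=\Phi$ on $\cO_+$.

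\smallskip
\emph{Step 3: $\tilde\Phi$ is an isometry near $p$.} Work in the coordinates $X_1$, and put $\tilde g_1=g_1$ and $\tilde g_2=\tilde\Phi^*g_2$. The coordinate functions solve both wave equations, so $\Box_{\tilde g_j}=-\tilde g_j^{ab}\p_a\p_b$. Near $p$ the covector $d\psi$ is timelike for both metrics. Divide each operator by the positive function $-\tilde g_j(d\psi,d\psi)$. We obtain operators $-G_j^{ab}\p_a\p_b$ for which $k=G_1-G_2$ satisfies $k(d\psi,d\psi)=0$.

By Proposition \ref{prop:directions}(b), a quadratic form that vanishes at $d\psi(p)$ and at all $d\phi_{1,i}(p)$, $i\in\mathcal I(p)$, is zero. By continuity,
\[
|k|\lesssim\sum_{i\in\mathcal I(p)}|k(d\phi_{1,i},d\phi_{1,i})|\qquad\text{near }p .
\]
For each $i\in\mathcal I(p)$, Lemma \ref{lem:transfer} applied to $\tilde\Phi$ gives fronts for the two operators that agree where $\psi>0$. Proposition \ref{prop:compare}(a), with $E=|k|$, yields $\norm{k}\lesssim\sigma^{-1}\norm{k}$. So $k=0$ near $p$, and $\tilde g_2=\lambda g_1$ there for some smooth $\lambda>0$.

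Now apply the identity
\[
\lambda\,\Box_{\lambda g_1}u=\Box_{g_1}u-\tfrac{n-1}{2}\,g_1(d\log\lambda,du)
\]
to the coordinate functions. Since $n\geq2$, it gives $d\lambda=0$. As $\lambda=1$ where $\psi>0$, the map $\tilde\Phi$ is an isometry near $p$. For each measured wave, $u_1-u_2\circ\tilde\Phi$ then solves the wave equation of $g_1$ and vanishes for $\psi\geq0$. By Lemma \ref{lem:energy}(a) it vanishes in a neighbourhood of $p$ that does not depend on the wave. Shrink $\cO$ so that all these conclusions hold on $\cO$.

\smallskip
\emph{Step 4: conclusion.} As $p_-$ increases to $p$ along a timelike curve, the compact sets $J^+(p_-)\cap\{\psi\leq0\}$ decrease to $\{p\}$. Choose $p_-\in I^-(p)$ for which this set lies in $\cO$. The maps $\tilde\Phi$ on $\cO$ and $\Phi$ on $\{\psi>0\}$ together define a match on $I^+(p_-)$. This set contains $p$, which contradicts the maximality of $\cU$.

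Hence $\Phi$ is defined on all of $\R^{1+n}$, and $\Phi^*g_2=g_1$. On the connected set $\R^{1+n}\setminus Q$, both $\Phi$ and the identity are local isometries, and they agree outside $C$. So $\Phi$ is the identity outside $Q$. It is thus a proper local diffeomorphism of $\R^{1+n}$, hence a covering map, and therefore a diffeomorphism.
\end{proof}

\end{document}
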